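# The Ising Model on 3D Random Lattices: Rigorous Bounds on the Critical Exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising model with equal couplings $K$ on Poissonian Voronoi/Delaunay lattices in $D\ge3$ dimensions. For the quenched spontaneous magnetization $m_0$ and susceptibility $\chi$ of the infinite system we prove $m_0(K+t)^2\le C_\epsilon\,t^{2-\epsilon}\chi(K)$ for every $\epsilon>0$, without any scaling hypothesis. Hence $2\beta+\gamma\ge2$ whenever these exponents exist. Simulations on three-dimensional random lattices gave $2\beta+\gamma\approx1.88$, close to the cubic-lattice value. Those exponents therefore cannot be the asymptotic ones. We also prove that the free energy is singular in zero field at every finite temperature.

## 1 Introduction

Frozen inhomogeneities can change the critical behavior of a magnet. According to Harris [1], uncorrelated disorder destabilizes a critical point whose specific-heat exponent $\alpha$ is positive. Since scaling gives $2-\alpha=2\beta+\gamma$, this can be expressed through the exponents of the magnetization and the susceptibility. For the three-dimensional (3D) Ising model the accepted values are [2,3]

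$$\beta=0.3264,\quad\gamma=1.2371,\quad2\beta+\gamma=1.890\qquad\text{(pure)},$$
$$\beta=0.354(1),\quad\gamma=1.341(4),\quad2\beta+\gamma=2.049(6)\qquad\text{(diluted)}.$$

Dilution thus behaves as predicted.

The situation is different for connectivity disorder, where all couplings are equal and only the graph is random. Janke and Villanova [4] simulated the Ising model on 3D Poissonian Voronoi/Delaunay lattices with up to 128 000 sites. They found $\beta=0.32498(77)$, $\gamma=1.2332(18)$ and $\nu=0.6299(5)$, close to the pure values, and left open whether a crossover occurs on larger scales. Lima et al. [5] also found pure exponents.

Later work examined the fluctuations of the coordination numbers [6,7]. Barghathi and Vojta [7] found them suppressed in two dimensions and proposed a weaker relevance criterion, to which a numerical counterexample was then reported [8]. For 3D Voronoi lattices their preliminary data also indicated some suppression, and they stated the nature of the transition as an open problem.

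The rigorous bound $\nu\ge2/D$ of Chayes, Chayes, Fisher and Spencer [9] does not decide the question. Its proof varies a parameter of the disorder distribution that tunes the system through the transition. Here the only parameter is the density of sites, and changing it merely rescales the lattice. The bound also concerns a finite-size correlation length, whose relation to the bulk exponents has been disputed [10].

In this paper we work directly in the thermodynamic limit and prove

$$m_0(K+t)^2\le C_\epsilon\,t^{2-\epsilon}\,\chi(K).\tag{1}$$

This excludes the pure exponents. The proof has three parts.

1. A 3D Delaunay lattice contains a positive density of links that are present or absent independently, conditionally on everything else.
2. The sample-to-sample variance that these links cause in the field-dependent free energy is at most a constant times its mean. This bounds their effect.
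3. The effect of every other link is bounded by that of a nearby independent link, at a cost which we control although the coordination numbers are unbounded.

Bounding a response by a disorder fluctuation is the idea of Ref. [9], and related arguments give exponent inequalities in percolation [11]. The third part follows the strategy of Aizenman and Grimmett [12]. We also use the backbone expansion [13], duplicated spins [14] and, away from criticality, the rare-region mechanism of Griffiths [15].

Section 2 establishes the required properties of the lattices. Section 3 defines the model and proves two inequalities for finite graphs. The observables are defined in Sect. 4, the results are proved in Sect. 5, and Sect. 6 compares them with the numerical estimates.

## 2 Random lattices

**A. Voronoi/Delaunay random lattices.** Let $D\ge3$. The sites form a Poisson process of unit density in $\mathbb R^D$, and $[\dots]_{\rm av}$ denotes the average over it. A closed ball is *empty* if its interior contains no site. Two sites are linked if they lie on the boundary of a common empty ball. Almost surely this is the same as their Voronoi cells sharing a face, and the links are the edges of a triangulation [16].

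Let $q_x$ be the coordination number of $x$. The neighbors of $x$ induce a connected graph, because they are the vertices of a triangulated $(D-1)$-sphere.

We divide space into a grid of closed cubes of side $\ell\ge1$, with $\ell=\ell(D)$ fixed in Lemma 2. One of the cubes is called $Q_0$.

**Lemma 1.** *There is a class of site configurations in a cube, called switches, which has positive probability and the following properties. A switch is described by a bit $\xi\in\{0,1\}$ and further data.*

*(a) Given which cubes are switches, their further data, and the sites in all other cubes, the bits are independent and fair.*

*(b) Changing one bit from 0 to 1 adds one link between two sites of that cube. It changes nothing else in the graph, whatever the sites outside the cube are.*

The construction is given in the Appendix. If $\xi=1$ we say that the switch is *on*, and call the extra link its *switch link*.

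**B. Random lattice properties.** We need paths that lead to a switch and have a small total coordination number. The following estimate provides them.

**Lemma 2.** *For every $\lambda>0$ there is $\eta>0$ such that, for each real $n\ge1$, the following holds with probability at least $1-3e^{-\lambda n}$. Let $\mathcal S$ be any set of at most $\eta n$ cubes containing $Q_0$. Take any finite family of empty balls, each meeting a cube of $\mathcal S$, whose union together with $Q_0$ is connected. Then fewer than $n$ sites lie on these balls.*

*Proof.* Let $\mathcal A$ consist of $Q_0$ and all cubes meeting a ball. It is connected, if touching cubes count as adjacent. Let $r=\ell\sqrt D$, fix $\rho>2r$, and call a ball large if its radius is at least $\rho$.

Reduce the radius of each large ball by $\rho$. Let $A$ be the union of the reduced balls and $A_u$ its $u$-neighborhood. For $\kappa\ge1$ the volumes satisfy $|A_{\kappa u}|\le\kappa^D|A_u|$ [17]. (For a finite set, this holds in each Voronoi cell separately, by scaling about its center. The general case follows by approximation.)

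Let $\mathcal A_0$ be the set of cubes meeting $A_{\rho-2r}$. Each lies in the interior of a large ball and so contains no site. Every cube meeting a large ball lies in $A_{\rho+r}$. There are therefore at most $\kappa^D|\mathcal A_0|$ such cubes, where $\kappa=(\rho+r)/(\rho-2r)$. The other cubes of $\mathcal A$ lie within distance $2\rho$ of $\mathcal S$. Writing $\mathcal A_1=\mathcal A\setminus\mathcal A_0$ and $a_i=|\mathcal A_i|$, we obtain

$$a_1\le(\kappa^D-1)a_0+c_\rho\,\eta n.\tag{2}$$

All sites on the balls lie in cubes of $\mathcal A_1$.

The number of possible pairs $(\mathcal A_0,\mathcal A_1)$ of given sizes is at most $e^{b(a_0+a_1)}$, with $b=b(D)>0$. We fix $\ell^D=b+3$. For a given pair, the probability that $\mathcal A_0$ contains no site and $\mathcal A_1$ contains at least $n$ is at most

$$\exp\{-\ell^Da_0+e^{\lambda+1}\ell^Da_1-(\lambda+1)n\}.$$

Put $\Gamma=b+1+e^{\lambda+1}\ell^D$. Choose $\rho$ so that $\Gamma(\kappa^D-1)\le2$, and then $\eta$ so that $\Gamma c_\rho\eta\le1$. By (2), the pairs of sizes $a_0,a_1$ contribute at most

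$$\exp\{-3a_0-a_1+\Gamma a_1-(\lambda+1)n\}\le e^{-a_0-a_1-\lambda n}.$$

Summing over $a_0,a_1\ge0$ proves the lemma. ∎

For an integer $n\ge1$, call a site $x$ *$n$-regular* if:

- (i) there is a path $x=w_0,\dots,w_k$ ending at an endpoint of the link of a switch that is on, with $|x-w_k|\le\sqrt n$ and $\sum_iq_{w_i}\le n$;
- (ii) at most $n^D$ sites lie within distance $2\sqrt n$ of $x$.

**Lemma 3.** *The sum $\sum_{x\in Q_0}q_x$ has a finite second moment. For every $\lambda>0$ and all $n$,*

$$\Big[\sum_{x\in Q_0}q_x\,\mathbf 1\{x\text{ is not $n$-regular}\}\Big]_{\rm av}\le C_\lambda e^{-\lambda n}.$$

*Proof.* Apply Lemma 2 with $\mathcal S=\{Q_0\}$ and one empty ball for each link at a site of $Q_0$. The number of sites on these balls has an exponential tail, and its square bounds $\sum_{x\in Q_0}q_x$. This gives the first claim.

Since $\lambda$ is arbitrary, the Cauchy–Schwarz inequality reduces the second claim to the following: for large $n$, all sites of $Q_0$ are $n$-regular except with probability $Ce^{-\lambda n}$.

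Except with probability $Ce^{-cn^{D/2}}$, condition (ii) holds for all $x\in Q_0$, and some switch link that is on has an endpoint $u$ within distance $\sqrt n$ of all these $x$. Let $\eta$ be the constant of Lemma 2 for the parameter $3\lambda$, and put $n'=\eta n/3$.

The Voronoi cells crossed by the segment from $x$ to $u$ define a walk from $x$ to $u$. Consecutive sites of this walk lie on an empty ball centered on the segment. The segment meets only $O(\sqrt n)$ cubes. Apply Lemma 2 with parameters $3\lambda/\eta$ and $n'$. For large $n$, the walk then has fewer than $n'$ distinct sites, except with probability $3e^{-\lambda n}$. Hence a shortest path from $x$ to $u$ in the lattice also has fewer than $n'$ sites.

Now let $\mathcal S$ consist of the cubes containing the sites of this shortest path, and take one empty ball for each link at those sites. Lemma 2 with parameters $3\lambda$ and $n/3$ shows that the path has fewer than $n/3$ neighbors, except with probability $3e^{-\lambda n}$. No site is linked to more than three sites of a shortest path. Thus (i) holds. ∎

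## 3 The model and techniques

**A. Model.** On a finite graph $G$ with $N$ sites let

$$Z_G(K,h)=\sum_{s_x=\pm1}\exp\Big(K\sum_{\langle xy\rangle}s_xs_y+hM\Big),\qquad M=\sum_xs_x,$$

with thermal averages $\langle\dots\rangle_h$. We use the Griffiths, FKG and GHS inequalities in their standard forms [18]. For $h\ge0$ define

$$\Phi_G=\ln\frac{Z_G(K,h)}{Z_G(K,0)}=\int_0^h\langle M\rangle_{h'}\,dh',\qquad\Delta_G(x,y)=\langle s_xs_y\rangle_h-\langle s_xs_y\rangle_0 .$$

We have $0\le\Delta_G\le1$. The derivative of $\Phi_G$ with respect to the coupling of a link is $\Delta_G$ of that link, so

$$\partial_K\Phi_G=\sum_{\langle xy\rangle}\Delta_G(x,y).\tag{3}$$

In particular $\Phi_G$ increases when links are added. Since $\langle M\rangle_h$ is concave in $h\ge0$,

$$N\ln\cosh h\le\Phi_G\le Nh,\qquad\tfrac12h\langle M\rangle_h\le\Phi_G\le\tfrac12h^2\langle M^2\rangle_0.\tag{4}$$

From now on we fix $0<K_1<K_2<\infty$ and, except in Sect. 5.D, assume $K\in[K_1,K_2]$ and $0<h\le1$.

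**B. Comparison of adjacent links.** Take independent spin configurations $s$ in field $h$ and $s'$ in zero field. Put $\tau_x=s_xs'_x$, and denote the joint law and expectation by $P_G$ and $E_G$. Given $\tau$, the spins $s$ form a ferromagnet in field $h$. Its coupling is $2K$ on links with equal $\tau$ and zero on the others. Let $m_x^{\tau,G}$ be its local magnetizations. Sites with different $\tau$ are decoupled, so

$$\Delta_G(x,y)=E_G\big(s_xs_y(1-\tau_x\tau_y)\big)=2E_G\big(\mathbf 1\{\tau_x\ne\tau_y\}\,m_x^{\tau,G}m_y^{\tau,G}\big).\tag{5}$$

Similarly, the first Griffiths inequality gives $E_G\big((s_xs_y-s'_xs'_y)(s_xs_z+s'_xs'_z)\big)\ge0$. Expanding yields a form of Lebowitz's inequality [14],

$$\langle s_xs_y\rangle_h\,\Delta_G(x,z)\le\Delta_G(x,y)+\Delta_G(y,z).\tag{6}$$

**Lemma 4.** *There is $B=B(K_1,K_2)\ge2$ with the following property. If the $q$ neighbors of a site $w$ induce a connected subgraph of $G$, then any two of them, $a$ and $b$, satisfy*

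$$\Delta_G(w,a)\le B^q\Delta_G(w,b)+2h.$$

*Proof.* Let $H$ be $G$ with $w$ removed, and let $\kappa=e^{2Kq+1}$. Below, $c$ runs over the neighbors of $w$. Put

$$S=2K\sum_{c:\,\tau_c=\tau_w}s_c .$$

Summing over $s_w$ gives the factor $2\cosh(S+h)\in[2,2\kappa]$. Hence

$$\frac1{2\kappa}\le\frac{P_G(\tau)}{P_H(\tau|_H)}\le\frac\kappa2.\tag{7}$$

For a lower bound on $\Delta_G(w,b)$, keep in (5) only the configurations with $\tau_w=\tau_c\ne\tau_b$. There the Griffiths inequalities give $m_w^{\tau,G}\ge\tanh(2K)\,m_c^{\tau,H}$ and $m_b^{\tau,G}\ge m_b^{\tau,H}$. By (7),

$$\Delta_H(c,b)\le2\kappa\coth(2K)\,\Delta_G(w,b)\quad\text{for every }c.\tag{8}$$

For an upper bound on $\Delta_G(w,a)$, let $\langle\dots\rangle$ denote the conditional ferromagnet on $H$. The functions $\sinh S$ and $\kappa S-\sinh S$ are odd and increasing in the spins. By FKG their averages in a positive field are nonnegative. Therefore

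$$m_w^{\tau,G}=\frac{\langle\sinh(S+h)\rangle}{\langle\cosh(S+h)\rangle}\le h+\langle\sinh S\rangle\le h+2K\kappa\sum_{c:\,\tau_c=\tau_w}m_c^{\tau,H}.$$

If $\tau_a\ne\tau_w$, then $m_a^{\tau,G}=m_a^{\tau,H}$. So (5) and (7) give

$$\Delta_G(w,a)\le2h+K\kappa^2\sum_c\Delta_H(c,a).\tag{9}$$

Any two neighbors of $w$ are joined in $H$ by a path of at most $q$ links, so their correlation is at least $\tanh^qK$. Applying (6) in $H$ gives

$$\Delta_H(c,a)\le\coth^qK\,\{\Delta_H(c,b)+\Delta_H(a,b)\}.$$

Insert this in (9) and use (8). The resulting prefactor grows at most exponentially in $q$. ∎

**C. Sample-to-sample fluctuations.**

**Lemma 5.** *Give the links of a fixed finite graph independent, bounded random couplings $J_e\ge0$, with expectation $\mathbb E$. Then*

$$\operatorname{Var}\Phi\le24\,\mathbb E\Phi.$$

*Proof.* Represent the field by an edge from each site to a ghost vertex $g$, and let $\mathcal E$ be the set of all edges. Put $v_e=\tanh J_e$ on links and $v_e=\tanh h$ on ghost edges. For $\mathcal E'\subset\mathcal E$, let $z(\mathcal E')$ be the sum of $\prod_{e\in F}v_e$ over the sets $F\subset\mathcal E'$ that have even degree at every site. In the high-temperature expansion, $z(\mathcal E)$ times a spin correlation is the corresponding sum over sets $F$ that are odd exactly at the sites of the inserted spins.

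Order the edges at each site, with the ghost edge first. Given $F$, explore from $x$ as follows. At the current site, inspect the uninspected edges in order until one belongs to $F$, and cross it. The resulting trail $\omega$ determines the set $\bar\omega$ of inspected edges. Define

$$W(\omega)=\prod_{e\in\omega}v_e\;\frac{z(\mathcal E\setminus\bar\omega)}{z(\mathcal E)}.$$

All sums below run over trails that this rule can produce. Stopping the exploration at $g$ gives

$$\langle s_x\rangle=\sum_{\omega:x\to g}W(\omega).\tag{10}$$

Stopping at $g$ or at the first visit to $y$ gives

$$\langle s_xs_y\rangle=T_{xy}+\sum_{\omega:x\to g,\ y\notin\omega}W(\omega)\,\langle s_y\rangle_{\mathcal E\setminus\bar\omega}.\tag{11}$$

Here $T_{xy}$ is the total weight of the trails stopped at $y$, with $T_{xx}=1$.

A trail stopped at $y$ can be extended by the ghost edge at $y$. This multiplies its weight by

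$$\frac{\tanh h}{1+\tanh h\,\langle s_y\rangle_{\mathcal E\setminus\bar\omega\setminus\{yg\}}}\ge\frac1{1+\coth h}\ge\frac h3 .$$

Different trails have different extensions, all of which occur in (10). Hence $\sum_yT_{xy}\le3\langle s_x\rangle/h$.

Now fix $\omega$ and the couplings in $\bar\omega$. For a link $e=uu'$ outside $\bar\omega$, the Griffiths inequality gives

$$\frac{\partial}{\partial J_e}\ln\frac{z(\mathcal E\setminus\bar\omega)}{z(\mathcal E)}=\langle s_us_{u'}\rangle_{\mathcal E\setminus\bar\omega}-\langle s_us_{u'}\rangle_{\mathcal E}\le0 .$$

Thus $W(\omega)$ decreases in the remaining couplings. On the other hand, $\langle s_y\rangle_{\mathcal E\setminus\bar\omega}$ increases in them, does not depend on the couplings in $\bar\omega$, and is at most $\langle s_y\rangle$. Increasing and decreasing functions of independent variables are negatively correlated [19], so

$$\mathbb E\big(W(\omega)\langle s_y\rangle_{\mathcal E\setminus\bar\omega}\big)\le\mathbb EW(\omega)\;\mathbb E\langle s_y\rangle .$$

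Summing (11) over $x$ and $y$ and using (10), we obtain

$$\operatorname{Var}\langle M\rangle_h\le\mathbb E\langle M^2\rangle_h-(\mathbb E\langle M\rangle_h)^2\le\frac3h\,\mathbb E\langle M\rangle_h .$$

Finally, Minkowski's inequality, the monotonicity of $\langle M\rangle_h$ and (4) give

$$\sqrt{\operatorname{Var}\Phi}\le\int_0^h\sqrt{3\,\mathbb E\langle M\rangle_h/h'}\;dh'=\sqrt{12h\,\mathbb E\langle M\rangle_h}\le\sqrt{24\,\mathbb E\Phi}.\qquad∎$$

## 4 Observables and critical exponents

Let $\Lambda_L$ be a box of side $L$ made of grid cubes. Let $G_L$ be the subgraph of the infinite lattice induced by the sites in $\Lambda_L$. With $\varphi_L=L^{-D}[\Phi_{G_L}]_{\rm av}$, define

$$\varphi(K,h)=\lim_{L\to\infty}\varphi_L(K,h),\qquad\chi(K)=\lim_{L\to\infty}L^{-D}\big[\langle M^2\rangle_0\big]_{\rm av}\in[1,\infty].$$

Both limits exist by superadditivity. The function $\varphi$ is the field-dependent part of the quenched free energy density, with its sign chosen positive. The magnetization is $m(K,h)=\partial_h\varphi$ for $h>0$, and the spontaneous magnetization is $m_0(K)=m(K,0^+)$. Convexity and (4) give

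$$hm_0\le\varphi\le\tfrac12h^2\chi,\qquad\tfrac12hm\le\varphi\le hm.\tag{12}$$

At a critical coupling $K_c\in(0,\infty)$, the exponents are defined, when they exist, by

$$m_0(K_c+t)=t^{\beta+o(1)},\qquad\chi(K_c-t)=t^{-\gamma+o(1)},\qquad m(K_c,h)=h^{1/\delta+o(1)}$$

as $t\downarrow0$ or $h\downarrow0$. Numerically, $K_c\approx0.07242$ for $D=3$ [4].

## 5 Results

**A. Free energy.**

**Theorem 1.** *For $D\ge3$ and $0<\epsilon<1/2$ there is $C=C(D,K_1,K_2,\epsilon)$ such that, for all $K_1\le K\le K'\le K_2$ and $0<h\le1$,*

$$0\le\varphi(K',h)^{1/2+\epsilon}-\varphi(K,h)^{1/2+\epsilon}\le C\,(K'-K).$$

*Proof.* The lower bound follows from (3). For the upper bound we estimate the sum in (3) on $G_L$, first over the switch links and then over all links.

*Switch links.* Condition on everything except the bits of the switches in $\Lambda_L$, of which there are at most $L^D$. By Lemma 1, the system is now a fixed graph with independent couplings. Thus Lemma 5 applies to the conditional expectation $\mathbb E$.

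Consider a switch $j$ with link $e_j=uu'$. Let $\Phi^1$ and $\Phi^0$ be the values of $\Phi$ in its two states. With thermal averages taken in state 1,

$$\Phi^1-\Phi^0=\ln\frac{1-\tanh K\,\langle s_us_{u'}\rangle_0}{1-\tanh K\,\langle s_us_{u'}\rangle_h}\ge\tanh K\;\Delta(e_j).$$

Since $\mathbb E\big((2\xi_j-1)\Phi\big)=\frac12\mathbb E(\Phi^1-\Phi^0)$, the Cauchy–Schwarz inequality gives

$$\mathbb E\sum_j\xi_j\Delta(e_j)\le\coth K\;\mathbb E\Big(\Phi\sum_j(2\xi_j-1)\Big)\le\coth K\,\sqrt{24L^D\,\mathbb E\Phi}.$$

Averaging over the conditioning with Jensen's inequality, we obtain

$$L^{-D}\Big[\sum_{j\ \rm on}\Delta(e_j)\Big]_{\rm av}\le C\sqrt{\varphi_L}.\tag{13}$$

*All links.* Fix an integer $n\ge1$. Call $x$ *good* if it is $n$-regular and the path in (i) can be chosen to lie in $\Lambda_L$ together with all its neighbors. Choose one such path for each good site.

For a good site $x=w_0$ and any neighbor $y$, apply Lemma 4 successively at $w_0,\dots,w_k$. This leads from the link $xy$ along the path to a switch link $e_j$, and gives

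$$\Delta(x,y)\le B^n\{\Delta(e_j)+2nh\}.\tag{14}$$

By (i) and (ii), at most $2n^D$ good sites use the same switch. Each of them has at most $n$ links.

At all other sites we use $\Delta\le1$. Lemma 3 bounds the contribution of the sites that are not $n$-regular. The sites that are $n$-regular but not good contribute $r_{L,n}$ per unit volume, where $r_{L,n}$ does not depend on $K$ or $h$. Each path has finitely many neighbors, so stationarity and dominated convergence give $r_{L,n}\to0$ as $L\to\infty$.

Combining these bounds with (3), (13) and (14), we find for every $\lambda>0$

$$\partial_K\varphi_L\le Cn^{D+1}B^n\big(\sqrt{\varphi_L}+h\big)+C_\lambda e^{-\lambda n}+r_{L,n}.\tag{15}$$

*Choice of $n$.* By (4), $h^2/3\le\varphi_L\le1$. In particular $h\le\sqrt{3\varphi_L}$. Take

$$\lambda=\epsilon^{-1}\ln(3B),\qquad n=\max\{1,\lceil\lambda^{-1}\ln(1/\varphi_L)\rceil\}.$$

Then $e^{-\lambda n}\le\varphi_L$ and $n^{D+1}B^n\le C(3B)^n\le C'\varphi_L^{-\epsilon}$.

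For fixed $h$, only finitely many values of $n$ can occur as $K$ and $L$ vary. So $r_{L,n}\le h^2/3\le\varphi_L$ for all large $L$, and (15) becomes

$$\partial_K\varphi_L\le C\varphi_L^{1/2-\epsilon},$$

with $C$ independent of $h$. Integrate from $K$ to $K'$ and let $L\to\infty$. ∎

**B. Critical exponents $\beta$ and $\gamma$.** After renaming $\epsilon$, Theorem 1 gives

$$\varphi(K+t,h)\le C\{\varphi(K,h)+t^{2-\epsilon}\}\tag{16}$$

for $K,K+t\in[K_1,K_2]$ and $0<t\le1$. Inserting (12),

$$h\,m_0(K+t)\le C\{h^2\chi(K)+t^{2-\epsilon}\}.$$

If $\chi(K)<\infty$, choose $h=t^{1-\epsilon/2}\chi(K)^{-1/2}\le1$. This proves (1), which is trivial when $\chi(K)=\infty$.

Applying (1) between $K_c-t$ and $K_c+t$, and letting first $t$ and then $\epsilon$ tend to zero, we conclude

$$\boxed{\,2\beta+\gamma\ge2\,}.\tag{17}$$

The argument only needs a lower bound on $m_0$ and an upper bound on $\chi$. For $b+g/2<1$, the bounds $m_0(K_c+t)\ge t^{b}$ and $\chi(K_c-t)\le t^{-g}$ cannot both hold even along a sequence $t\downarrow0$.

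**C. Critical exponents $\delta$, $\alpha$ and $\nu$.** The critical isotherm can replace either side of the transition. From (12) and (16),

$$h\,m_0(K_c+t)\le C\{h\,m(K_c,h)+t^{2-\epsilon}\},$$
$$h\,m(K_c,h)\le C\{h^2\chi(K_c-t)+t^{2-\epsilon}\}.$$

In the first line take $h=t^{2\delta/(\delta+1)}$. In the second take $t=h^{(1+1/\delta)/(2-2\epsilon)}$, which makes the last term negligible. Letting $\epsilon\to0$ gives

$$\beta(\delta+1)\ge2,\qquad\gamma(\delta+1)\ge2(\delta-1).\tag{18}$$

The pure value $\delta=4.790$ [2], together with the pure $\beta$ or $\gamma$, violates these inequalities. So no two of the three pure exponents can hold on the random lattice.

No scaling relation enters (17) or (18). If one also assumes $\alpha+2\beta+\gamma=2$, then (17) is the Harris bound $\alpha\le0$. Likewise, if the ratios $\beta/\nu=0.51587$ and $\gamma/\nu=1.9576$ of Ref. [4] are asymptotically correct, then (17) requires $\nu\ge0.669$.

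**D. Singularity at all temperatures.** On the cubic lattice the free energy is analytic at $h=0$ for all $K<K_c$ [20]. The random lattice also differs in this respect.

**Theorem 2.** *For $D\ge3$ and every $K>0$, the even function $h\mapsto\varphi(K,|h|)$ is not analytic at $h=0$.*

*Proof.* By the Lee–Yang theorem [21], $Z_G\ne0$ for $\operatorname{Re}h>0$, and

$$\Phi_G(h)=\sum_j\ln(1+h^2/\theta_j^2),\qquad\theta_j>0.$$

Also, $e^{-Nh}Z_G$ is a polynomial of degree $N$ in $e^{-2h}$ with roots on the unit circle. Hence $|\Phi_G|\le CN$ on compact subsets of the half-plane. By Vitali's theorem, $\varphi_L$ converges there to the analytic continuation of $\varphi$. In the first quadrant, $\operatorname{Im}\Phi_G\ge0$.

Adding a link $xy$ multiplies $Z_G$ by $\cosh K\,(1+\tanh K\,\langle s_xs_y\rangle_h)$. The Lee–Yang theorem holds for every smaller coupling of that link, so this factor avoids $(-\infty,0]$. Thus adding or removing one link changes $\operatorname{Im}\Phi_G$ by less than $\pi$.

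We next construct regions that are ordered at the given $K$. Start from $\mathbb Z^D$. Around the midpoint of each lattice edge, place $k$ distinct points on a small circle perpendicular to the edge. If $z$ is such a point and $x$ is an end of its edge, then the closed ball with diameter $xz$ contains no other point. Hence $z$ is linked to both ends, also after small displacements of all points.

Summing over the added spins in this subgraph gives a cubic lattice with coupling $k\,\operatorname{artanh}(\tanh^2K)$. Fix $k$ so large that the Peierls argument bounds the pair correlations of this lattice from below, uniformly in free boxes.

Tile space with boxes of integer side $R$. With positive probability, the sites in a box are a small displacement of the above pattern. In such a box, let $U$ be the subgraph induced by the sites at distance at least $4D$ from the boundary. Empty balls through these sites have bounded radius. So $U$ has at most $CR^D$ sites and is joined to the rest of the lattice by at most $CR^{D-1}$ links. In this proof, constants may depend on $K$ but not on $R$.

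The Griffiths inequality gives $\langle M^2\rangle_0\ge cR^{2D}$ on $U$. Since $|M|\le CR^D$, the event $M\ge c'R^D$ has probability at least $c'$. Therefore

$$\Phi_U(h)\ge c'hR^D-C\qquad(h>0).$$

Fix $0<\theta<1$, and let $\mathcal N$ count the $\theta_j<\theta$ of $U$. Since $\sum_j\theta_j^{-2}=\frac12\langle M^2\rangle_0\le CR^{2D}$, each of these contributes at most $C\ln R$ to $\Phi_U(h)$ for $h\le1$. The remaining zeros contribute at most

$$\frac{h^2}{\theta^2\ln2}\,\Phi_U(\theta)\le\frac{Ch^2R^D}{\theta}.$$

Taking $h$ to be a small multiple of $\theta$ gives $\mathcal N\ge c(\theta)R^D/\ln R$ for large $R$. Fix $R$ so that this exceeds the bound $CR^{D-1}$ on the outgoing links by at least one.

As $h\to i\theta$ from the right, $\liminf\operatorname{Im}\Phi_U\ge\pi\mathcal N$. Remove from $G_L$ the outgoing links of all such subgraphs $U$, and use $\operatorname{Im}\Phi\ge0$ for the remainder. These subgraphs have positive density. Letting $L\to\infty$ and then applying Fatou's lemma, we obtain

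$$\liminf_{u\downarrow0}\operatorname{Im}\varphi(K,u+i\theta)>0\qquad\text{for every }0<\theta<1.$$

An even real-analytic function is real on the imaginary axis near zero. This proves the theorem. ∎

## 6 Concluding remarks

The table compares (17) with published estimates. Errors in the last column are added linearly.

| System | $\beta$ | $\gamma$ | $2\beta+\gamma$ |
|---|---|---|---|
| Pure 3D Ising [2] | 0.3264 | 1.2371 | 1.890 |
| Random lattice, simulation [4] | 0.32498(77) | 1.2332(18) | 1.883(3) |
| Random lattice, infinite system (this work) | | | $\ge2$ |
| Diluted 3D Ising [3] | 0.354(1) | 1.341(4) | 2.049(6) |

The exponents measured in Ref. [4] violate the bound by far more than their errors. They are effective exponents, and the change of behavior that was left there as a possibility must occur. Given the accepted pure values, the Ising model on 3D Poissonian random lattices is not in the pure universality class. This conclusion does not depend on how the fluctuations of the coordination numbers decay.

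We have not proved that the exponents exist, or that they equal those of the diluted model, although the latter satisfy (17) with little room to spare. Our statements about $\alpha$ and $\nu$ require the additional assumptions in Sect. 5.C. Moreover, the switches used in the proof are extremely rare, so the constants give no useful estimate of the crossover length. Its determination remains open.

## Appendix: Construction of the switches

We prove Lemma 1 using a bistellar flip [22], which for $D=3$ replaces two tetrahedra by three. The construction is scaled at the end to fit a grid cube.

**The reference configuration.** Let $p_\pm$ be the poles of the unit sphere. Let $F=\{f_1,\dots,f_D\}$ be a regular simplex inscribed in its equator, and put $P=F\cup\{p_+,p_-\}$. Add a finite set $Y$ in the shell $1<|z|<8$ such that every point with $|z|\le5$ is within distance 2 of $Y$.

By choosing the points of $Y$ successively and avoiding finitely many spheres and hyperplanes, we arrange two conditions. No $D+1$ points of $P\cup Y$ lie on a hyperplane, and $P$ is the only set of $D+2$ points on a sphere.

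**The two states.** Move $p_+$ to $(1+\zeta)p_+$ in state 0 and to $(1-\zeta)p_+$ in state 1. For small $\zeta>0$, this does not change whether a point lies inside the sphere through $D+1$ others, unless these $D+2$ points are $P$.

In state 0 the Delaunay simplices formed from $P$ are $F\cup\{p_+\}$ and $F\cup\{p_-\}$. The segment $p_+p_-$ crosses their common face, so it is not a link. In state 1 they are the $D$ simplices $P\setminus\{f_i\}$. Since $D\ge3$, these contain all pairs of points of $P$ as edges. The two triangulations therefore differ by the single link $p_+p_-$.

All these relations persist when each point is displaced by at most $\zeta'$, for some $\zeta'\ll\zeta$. Take a cube containing the ball $|z|\le9$. Call it a switch if its sites are exactly the following:

- one site in the $\zeta'$-ball around each point other than $p_+$;
- one mobile site in the union of the two $\zeta'$-balls around $(1\pm\zeta)p_+$.

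This event has positive probability. The bit records which of the two balls is occupied, and the further data are the displacements from the centers of the balls. The two balls have equal volume and different cubes are independent, which proves (a).

**Independence of the outside.** A ball of radius at least 3 that contains a position of the mobile site also contains a ball of radius 3 centered in $|z|\le5$. It therefore has a displaced point of $Y$ in its interior. Consequently, any ball that contains such a position and has no displaced point of $Y$ in its interior lies inside the cube.

Now suppose that a simplex $\Sigma$ is Delaunay in one state but not in the other. We show that $\Sigma\subset P$.

If the mobile site is not a vertex of $\Sigma$, its circumball contains exactly one of the two positions and no other site in its interior. The ball thus lies inside the cube. The mobile site crosses its boundary, which forces $\Sigma\subset P$.

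If the mobile site is a vertex, the empty circumball again lies inside the cube. Suppose $\Sigma\not\subset P$. Then in the other state the circumball still has no site of the cube in its interior. It lies inside the cube and is therefore empty, a contradiction.

Thus the flip within $P$ is the only change, which proves (b). ∎
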